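\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{lm}{Lemma}
\newtheorem{tm}{Theorem}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\mbar}[1]{\overline{M}_{#1}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}

\title{On the cusp form motives in higher genus and level~$1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

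\begin{document}

\begin{abstract}
We show that in every genus the Chow motive of the moduli space of stable
pointed curves is a polynomial in the Lefschetz motive and in motives
$S_{g,\lambda}$, which realize the intersection cohomology of the symplectic
local systems on the Satake compactification of $M_g$. In genus~$1$ these are
the cusp form motives of Consani and Faber. In genus~$2$ we go on to cut out,
for every weight $(j,k)$ with $k\ge3$, a Chow motive for the Siegel cusp forms
on $\Sp(4,\Z)$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the construction of Chow motives for cusp forms
of level~$1$ beyond genus~$1$. The motive $S[k]$ of elliptic cusp forms of
weight $k$ was obtained by Scholl \cite{Sc} from Kuga--Sato varieties. Consani
and Faber \cite{CF} found it in the moduli space of stable pointed curves: for
$n>1$, the alternating part of $H^*(\mbar{1,n})$ is the parabolic cohomology
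attached to cusp forms of weight $n+1$. Petersen \cite{Pe1} carried this over
to higher level. Consani and Faber expected a suitable generalization to lead
towards the motives of Siegel modular forms. We extend their theorem to every
genus and every representation of the symmetric group $\Sigma_n$, and we
construct the Siegel motives in genus~$2$.

Let $M_g^*$ be the closure of the locus of Jacobians in the Satake
compactification $A_g^*$. A partition $\lambda$ with at most $g$ parts defines
a symplectic local system $V_\lambda$. We write $\LL$ for the Lefschetz motive
and $\mathbb S_\kappa$ for the Schur functor of a partition $\kappa$. All
projectors are defined over $\Q$ and are idempotent modulo rational equivalence.

\medskip\noindent{\bf Theorem A.} {\em Let $n=|\lambda|$ if $g\ge2$, and
$n=|\lambda|+1$ if $g=1$. There is a projector $\Pi_\lambda$ on $\mbar{g,n}$ with
$$\Pi_\lambda\bigl(H^{i+|\lambda|}(\mbar{g,n},\Q)\bigr)\cong\IH^i(M_g^*,V_\lambda)
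\quad\text{for all }i.$$
Put $S_{g,\lambda}=(\mbar{g,n},\Pi_\lambda)$. For all $g$ and $n$ with
$2g-2+n>0$, each $\Sigma_n$-isotypic part of the Chow motive of $\mbar{g,n}$
is a finite direct sum of motives}
$$\LL^i\otimes\mathbb S_{\kappa_1}(S_{g_1,\lambda_1})\otimes\dots\otimes
\mathbb S_{\kappa_r}(S_{g_r,\lambda_r}),\qquad \sum_s|\kappa_s|\,g_s\le g.$$

For $n>1$, the motive $S_{1,n-1}$ is the motive $S[n+1]$ of \cite{CF}. In
genus~$2$, the motive $S_{2,\lambda}$ is in general too large to be the motive
of Siegel cusp forms. Its cohomology also contains endoscopic classes or Tate
classes, and our main task is to remove them. Let
$H^3_{\rm hol}\subset H^3_!(\cA_2,V_{j+k-3,k-3})$ be the part of the parabolic
cohomology whose Hecke eigenvalues are those of holomorphic cusp forms of
weight $\Sym^j\otimes\det^k$ for $\Sp(4,\Z)$.

\medskip\noindent{\bf Theorem B.} {\em Let $j\ge0$ be even, let $k\ge3$, and
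put $n=j+2k-6$. There is a projector $\Pi_{j,k}$ on $\mbar{2,n}$ with}
$$\Pi_{j,k}\bigl(H^*(\mbar{2,n},\Q)\bigr)=\Pi_{j,k}\bigl(H^{n+3}(\mbar{2,n},\Q)\bigr)
\cong H^3_{\rm hol}.$$

The isomorphisms in both theorems also hold $\ell$-adically, as Galois modules.
Up to semisimplification, the motive of Theorem~B therefore realizes the sum of
the four-dimensional Galois representations of a basis of eigenforms. The one
exception is that a Saito--Kurokawa lift contributes only its pure part of
rank~$2$. Adding $\LL^{k-1}\oplus\LL^{k-2}$ for each such lift gives a Chow
motive $S[j,k]$ whose rank is four times the dimension of the space of cusp forms.

The motive $S[j,k]$ was postulated by Faber and van der Geer \cite{FG}; in
\cite{BFG} it is a conjectural element of a Grothendieck group. The
corresponding formula for Galois representations was proved for all weights by
Petersen \cite{Pe2}. The closest earlier constructions are those of Wildeshaus.
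He lifts the intersection cohomology of Siegel varieties to Chow motives
\cite{Wi2}, and he obtains Grothendieck motives for eigenforms of genus~$2$ and
regular weight \cite{Wi3}. This gives motives with the same realizations as
$S_{g,\lambda}$ for $g\le3$ and $|\lambda|$ even. It leaves the endoscopic
part in the Chow motive, and it does not apply to the odd local systems on
$M_3$ or to $g\ge4$. We borrow from him the use of weights and of
conservativity for motives of abelian type. Theorem~A comes from a motivic
decomposition theorem for the Torelli map, of the kind conjectured by Corti and
Hanamura \cite{CH}.

We do not prove that $S[j,k]$ splits into motives of individual eigenforms
modulo rational equivalence. We obtain that splitting only modulo homological
equivalence. For $g\ge3$ we do not separate the cohomological degrees of
$S_{g,\lambda}$.

Section~2 gives a criterion for splitting motives over $A_g^*$, and section~3
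applies it to prove Theorem~A. Section~4 treats the Hecke correspondences of
genus~$1$ modulo rational equivalence. Sections~5 and~6 account for the
endoscopic classes and the Tate classes by algebraic cycles. Theorem~B is
deduced in section~7.

\section{Motives over the Satake compactification}

This section fixes the framework and proves a splitting criterion. Varieties
are defined over $\Q$ and Chow groups have rational coefficients. Roman letters
denote coarse moduli spaces and script letters denote stacks. Constructions on
$\cA_g$ and related stacks are made with an auxiliary level structure. They are
transported to the coarse spaces by taking direct images and invariants.

Let $\DM(B)$ be the category of constructible Beilinson motives over a variety
$B$ \cite{CD}. Its six operations commute with the Betti and $\ell$-adic
realizations \cite{Ay1,Ay2}. We put $\LL=\Q(-1)[-2]$, write $h(X/B)=t_*\Q_X$
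for a proper map $t:X\to B$, and write $R\Gamma$ for the direct image to the
base field.

We use the weight structure of \cite{Bo,He}. The functors $f^*$ and $f_!$
preserve weights $\le0$, the functors $f^!$ and $f_*$ preserve weights $\ge0$,
and $[1]$ raises weights by $1$. Every morphism from weights $\le w$ to weights
$>w$ is zero. Over a field, the objects of weight~$0$ are the Chow motives. If
$X$ has dimension $d$ and finite quotient singularities, then $h(X/B)$ has
weight~$0$ and its Verdier dual is $h(X/B)\otimes\LL^{-d}$. The localization
triangle gives the following extension property.
\begin{itemize}
\item[(E)] If $M$ has weights $\le0$ and $N$ has weights $\ge0$, then every
morphism $M\to N$ given over an open subset of $B$ extends to $B$.
\end{itemize}

A motive over $A_g^*$ is also regarded as a motive over $A_{g'}^*$ for
$g'\ge g$. Taking products of abelian varieties defines finite morphisms
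$\mu:A_g^*\times A_{g'}^*\to A_{g+g'}^*$. Hence $P*Q=\mu_*(P\boxtimes Q)$ is a
commutative tensor product, which $R\Gamma$ turns into the usual one. The
Torelli morphism $t:\mbar{g,n}\to A_g^*$ sends a stable curve to the Jacobian
of its normalization (\cite{FC}, Ch.~V).

Call a motive over $B$ {\em abelian} if its restriction to every complex point
of $B$ lies in the thick tensor subcategory of $\DM(\C)$ generated by the
motives of curves and the Tate twists.

\begin{lm}\label{cons}
The motives $h(\mbar{g,n}/A_g^*)$ are abelian, and so are their $*$-products
and the summands of these. A morphism of abelian motives is an isomorphism if
its Betti realization is one.
\end{lm}

\begin{proof}
By Torelli's theorem and the uniqueness of the decomposition of a principally
polarized abelian variety, a point of $A_g^*$ determines the components of
positive genus of the normalization. So a fiber of $t$ is stratified by finite
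quotients of products of spaces $M_{0,m}$ and configuration spaces of fixed
curves. In genus~$1$ one of the points is taken as the origin. The first
assertion follows by base change, localization and the finiteness of $\mu$.

For the second, consider the cone. Its restriction to each complex point has
zero realization, and so vanishes by \cite{Wi1}, Thm.~1.12. Every point of $B$
is the image of a complex point, and these restrictions form a conservative
family \cite{Ay2}.
\end{proof}

The local system $V_\lambda$ descends to a dense open subset of $M_g^*$, unless
$g\le2$ and $|\lambda|$ is odd, in which case we replace it by $0$. Let
$\IC_{g,\lambda}$ be its intermediate extension, placed generically in
degree~$0$. A {\em lift} is an abelian motive $P_{g,\lambda}$ of weight~$0$
with realization $\IC_{g,\lambda}[-|\lambda|]$. Suppose lifts have been chosen
for some pairs $(g,\lambda)$. A {\em monomial} is a motive
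$$\LL^i\otimes\mathbb S_{\kappa_1}(P_{g_1,\lambda_1})*\dots*
\mathbb S_{\kappa_r}(P_{g_r,\lambda_r}),$$
where the pairs $(g_s,\lambda_s)$ are distinct and the Schur functors refer to
$*$. Its genus is $\sum|\kappa_s|g_s$. By the Littlewood--Richardson rule, a
product of monomials is a direct sum of monomials.

\begin{lm}\label{simple}
The realization of a nonzero monomial is a shifted simple perverse sheaf.
\end{lm}

\begin{proof}
The realization is nonzero by Lemma~\ref{cons}. The product map on
$\prod_s(M_{g_s}^*)^{|\kappa_s|}$ is finite. Generically it is a Galois
covering of its image, and the group permutes the factors of equal genus. The
exterior product of the local systems is absolutely irreducible, with
stabilizer $G=\prod_s\Sigma_{|\kappa_s|}$. The direct image is therefore the
intermediate extension of a semisimple local system with endomorphism algebra
$\Q[G]$. A primitive idempotent cuts out a simple summand.
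\end{proof}

For a motive $Q$, let $\overline Q$ be the graded sum of the perverse
cohomology sheaves of its realization. If $Q$ has weight~$0$, then
$\overline Q$ is semisimple by the decomposition theorem.

\begin{lm}\label{split}
Let $\xi:A\to Q$ and $\eta:Q\to A'$ be morphisms of motives of weight~$0$,
where $A$ and $A'$ are finite sums of monomials. Let $O\subset\overline Q$ be a
sum of isotypic components. Assume that $O$ lies in the image of
$\overline\xi$ and that $\overline\eta$ is injective on $O$. Then
$Q\cong A_0\oplus Q_1$, where $A_0$ is a partial sum of $A$ and
$\overline{Q_1}\cong\overline Q/O$.
\end{lm}

\begin{proof}
By Lemma~\ref{simple} we can choose partial sums $A_0$ of $A$ and $A_0'$ of
$A'$ such that $\overline{A_0}\to O$ and $O\to\overline{A_0'}$ are
isomorphisms. The composition $A_0\to Q\to A_0'$ is then an isomorphism, by
Lemma~\ref{cons}.
\end{proof}

\section{The contribution of the smaller moduli spaces}

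Here we find the part of $Q=h(\mbar{g,n}/A_g^*)$ that comes from moduli spaces
of smaller dimension. Assume $g\ge1$. Put $e=n$ if $g\ge2$, and $e=n-1$ if
$g=1$. Call a simple perverse sheaf {\em new} if it is a shift of
$\IC_{g,\lambda}$ with $|\lambda|=e$, and {\em old} otherwise.

Let $\xi:A\to Q$ be the sum of the following morphisms: the Gysin maps of the
gluing morphisms onto the boundary divisors, the pull-backs along the maps
forgetting the $i$th point, and these pull-backs multiplied by $\psi_i$. Let
$\eta:Q\to A'$ be the Verdier dual of $\xi$, suitably twisted. Its components
include the restrictions along the gluing morphisms.

\begin{lm}\label{generic}
The image of $\overline\xi$ contains the old summands of $\overline Q$ with
support $M_g^*$. The new part of the realization of $Q$ is
$$\bigoplus_{|\lambda|=e}\IC_{g,\lambda}[-e]\otimes W_\lambda.$$
Here $W_\lambda$ is the irreducible representation of $\Sigma_n$ given by the
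conjugate partition of $\lambda$ if $g\ge2$, and the alternating representation
if $g=1$.
\end{lm}

\begin{proof}
We look at the stalks at a general curve $C$. They are the
$\mathrm{Aut}(C)$-invariants in the cohomology of the fibers of the
corresponding stacks. The fiber $F$ of $\overline{\mathcal M}_{g,n}$ is a
normal crossing compactification of a configuration space
$F^\circ\subset C^e$, and it maps onto $C^e$. Let $K\subset H^*(F)$ be the
image of $\xi$. By \cite{De}, $K$ contains every class that vanishes on
$F^\circ$, and $H^*(F)$ and $H^*(C^e)$ have the same image in $H^*(F^\circ)$.
Thus $H^*(F)=K+H^*(C^e)$.

A K\"unneth component with $H^0(C)$ in some position is a pull-back along a
forgetful map. Consider one with $H^2(C)$ in position $i$. On $F^\circ$ it is
$\psi_i$ times such a pull-back if $g\ge2$, and it is zero if $g=1$. The
diagonals also vanish on $F^\circ$. Hence $K$ contains the tensors in
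$H^1(C)^{\otimes e}$ that have the symplectic form in two positions.

By Weyl's construction, the quotient of $H^1(C)^{\otimes e}$ by these tensors
is $\bigoplus_{|\lambda|=e}V_\lambda\otimes W_\lambda$. The partition is
conjugated because $H^1$ is odd. For the action of the full group $\Sigma_n$ in
genus~$1$, see \cite{CF}, Prop.~1. This proves the first assertion. By
induction on $e$, the source of $\xi$ involves only the $V_\lambda$ with
$|\lambda|<e$. So $H^*(F)$ and its subspace $H^*(C^e)$ have the same new part.
\end{proof}

The next argument uses the intersection forms of de Cataldo and Migliorini
\cite{dCM}.

\begin{lm}\label{special}
The map $\overline\eta$ is injective on the summands of $\overline Q$ whose
support $Z$ is smaller than $M_g^*$.
\end{lm}

\begin{proof}
Over the open set $t(M_{g,n})$, the map from the stack is a smooth proper map
followed by a proper quasi-finite map. So $Z$ does not meet this open set. The
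fiber $F$ of $t$ over a general point $z\in Z$ therefore lies in the boundary.
Its inverse image $\widetilde F$ under the gluing morphisms maps onto it, and
the kernel of $H^m(F)\to H^m(\widetilde F)$ has weights $<m$ (\cite{De},
8.2.5). By \cite{Sa}, the summands with support $Z$ contribute to $H^m(F)$ a
pure substructure of weight $m$. Hence $\eta$ is injective on their stalks at
$z$.

Near $z$, let $i$ be the inclusion of $Z$, and let $R$ be the realization of
$A'$. On these summands the map on stalks factors through $i^!R\to i^*R$. For
an intersection complex with support larger than $Z$, that map is zero on
cohomology sheaves, by the support and cosupport conditions. The map on stalks
is therefore the one induced by $\overline\eta$.
\end{proof}

Duality preserves supports and the class of old sheaves. So Lemmas~\ref{generic}
and~\ref{special} show that the whole old part of $\overline Q$ lies in the
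image of $\overline\xi$, and that $\overline\eta$ is injective on it.

We now argue by induction on $\dim\mbar{g,n}$. In genus~$0$, the motive $Q$ is
a sum of powers of $\LL$ \cite{Ke}. Let $g\ge1$. The motives $A$ and $A'$ are
sums of twists of $*$-products of motives of smaller moduli spaces. By
induction they are sums of monomials of genus $\le g$. Write
$Q=\bigoplus_WQ_W\otimes W$, where $W$ runs over the irreducible
representations of $\Sigma_n$, and apply Lemma~\ref{split} to each $Q_W$ and
its old part. If $W=W_\lambda$, the remaining summand is a lift of
$\IC_{g,\lambda}$, which we take as $P_{g,\lambda}$. For the other $W$, the
remaining summand has zero realization and vanishes by Lemma~\ref{cons}. The
induction yields the following.

\begin{tm}\label{relative}
Each $\IC_{g,\lambda}$ has a lift $P_{g,\lambda}$ that is a summand of
$h(\mbar{g,n}/A_g^*)$, with $n$ as in Theorem~A. For all $g$, $n$ and $W$, the
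motive $Q_W$ is a finite direct sum of monomials of genus $\le g$.
\end{tm}

Theorem~A follows with $S_{g,\lambda}=R\Gamma(P_{g,\lambda})$. For $g=1$ and
$n>1$, the alternating part of $Q$ has no old summand. Indeed, there is none
with full support, by \cite{CF}, Prop.~1, Lemma~2 and the proof of Lemma~5. One
supported at the cusp would contribute a Tate class, contrary to the main
theorem of \cite{CF}. Thus $S_{1,n-1}=S[n+1]$.

We record two more properties. Let $\cV_\lambda$ be the relative Chow motive on
$\cA_g$ that is cut out by Weyl's construction from the tensor powers of $h^1$
of the universal abelian variety \cite{An}.

\begin{lm}\label{open}
The motive $P_{g,\lambda}$ is Verdier self-dual up to a power of $\LL$. For
$g\le2$, its restriction to $A_g$ is isomorphic to $\cV_\lambda$.
\end{lm}

\begin{proof}
We may assume $P_{g,\lambda}\ne0$. The twisted dual is a summand of $Q$ with
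the same new realization. By Lemma~\ref{cons}, its projection to one of the
copies of $P_{g,\lambda}$ is an isomorphism.

Over $t(M_{g,n})$, the curve and its Jacobian have the same $h^1$. Pull-back
from the $e$th power of the curve gives there a morphism
$\cV_\lambda\to P_{g,\lambda}$ with nonzero realization. It extends to $A_g$ by
(E). For $g\le2$ both realizations are simple on $A_g$, so Lemma~\ref{cons}
applies.
\end{proof}

\section{Hecke correspondences in genus~$1$ and rational equivalence}

In this section we show that Hecke correspondences satisfy polynomial equations
on the Chow motive $S=S[j+2]$, for even $j>0$. More precise relations between
graphs of isogenies have been obtained by Du \cite{Du}, using Kummer surfaces.
We need only a finiteness statement, and we give a short proof of it. The proof
compactifies a space of maps by a projective space, as in \cite{Gi}. Extension
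of the base field is injective on Chow groups, so we work over $\C$.

Put $Y=A_1$, $M_c=R\Gamma_c(Y,\cV_j)$ and $M=R\Gamma(Y,\cV_j)$.

\begin{lm}\label{cusp}
The maps $\End(S)\to\Hom(M_c,S)\to\Hom(M_c,M)$ are bijective.
\end{lm}

\begin{proof}
Let $i$ be the inclusion of the cusp. The motive $i^*P_{1,j}$ comes from a
mixed Tate motive over $\Q$, by the stratification used for Lemma~\ref{cons}.
Its $\ell$-adic realization is $\Q_\ell[-j]$. So it is $\Q[-j]$, which has
weight $-j$. Dually, $i^!P_{1,j}$ has weight $j$. Now use the triangles
$M_c\to S\to i^*P_{1,j}$ and $i^!P_{1,j}\to S\to M$, and the fact that $M_c$
has weights $\le0$.
\end{proof}

In particular, there is a ring homomorphism $\End(M_c)\to\End(S)$.

Let $\cK$ be the $j$th fiber power of the universal curve of level~$3$,
$$x_0^3+x_1^3+x_2^3=3s\,x_0x_1x_2\qquad(s^3\ne1).$$
Scholl's projector on $\cK$ belongs to the character of
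$(E[3]\rtimes\{\pm1\})^j\rtimes\Sigma_j$ that is trivial on translations and is
the sign on the other factors. Combine it with the average over
$\SL(2,\mathbb F_3)$, and let $\Pi$ be the resulting projector on both factors
of $\cK\times\cK$. Then $\Hom(M_c,M)=\Pi\,\CH_{j+1}(\cK\times\cK)$.

Let $C_d\subset Y\times Y$ be the curve of cyclic isogenies of degree $d$, and
put
$$\cC=\varinjlim_d\ \Pi\,\CH_{j+1}\bigl((\cK\times\cK)|_{C_1\cup\dots\cup C_d}\bigr).$$
These correspondences are proper over both factors. So $\cC$ is an algebra, and
it acts on $M_c$ and on $S$. Let $\cH$ be its image in $\End(S)$.

Over the generic point of $C_d$, an element of $\cC$ defines a map between the
two pull-backs of $V_j$. By Schur's lemma, this map is a multiple of the one
induced by the isogeny. Let $\cN\subset\cC$ be the ideal on which all these
multiples vanish. The graphs of the cyclic isogenies give a basis $[C_d]$ of
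$\cC/\cN$.

\begin{lm}\label{nil}
The image of $\cN$ in $\cH$ is a nilpotent ideal.
\end{lm}

\begin{proof}
Let $E$ be the geometric generic elliptic curve. The curves $C_d$ are
generically \'etale over $Y$. So an element of $\cC$ gives a matrix of
morphisms between the motives $\cV_j(E')$, with $E'$ isogenous to $E$, and
composition is matrix multiplication. All these motives are isomorphic to
$\cV_j(E)$, which is finite-dimensional. Its homologically trivial
endomorphisms form a nilpotent ideal \cite{Ki,AK}. Hence, for some $r$, the
elements of $\cN^r$ are supported over finite subsets of $Y\times Y$.

A correspondence supported over a point $(x,y)$ factors as
$$M_c\to i_x^*\cV_j\to i_y^!\cV_j\to M_c.$$
The composition $i_y^!\cV_j\to M_c\to i_{x'}^*\cV_j$ is zero, since distinct
fibers of $\cK$ are disjoint and each fiber has trivial normal bundle. Thus
$\cN^{2r}$ acts as zero.
\end{proof}

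\begin{lm}\label{relation}
For each $d>j$, there is an element of $\cC$ that acts as zero on $S$ and is
congruent modulo $\cN$ to $\sum_{i\le d}y_i[C_i]$, with $y_d>0$.
\end{lm}

\begin{proof}
Write the points of $\cK\times\cK$ as $(E,p_1,\dots,p_j;E',q_1,\dots,q_j)$. Let
$U$ be the open set where none of the points $p_i$, $q_i$ and $p_i-p_{i'}$
(with $i\ne i'$) is $3$-torsion. Each component of the complement is fixed
pointwise by an element on which Scholl's character is $-1$. So $\Pi$ kills all
cycles supported on the complement.

Let $\tau$ be the point of order~$3$ whose translation is
$\mathrm{diag}(1,\zeta,\zeta^2)$, with $\zeta=e^{2\pi i/3}$. Let $L_0$ be the
bundle $\mathcal O(d\cdot0)$ on $E/\tau$, and $L$ its pull-back to $E$.
Consider the triples $\sigma=(\sigma_0,\sigma_1,\sigma_2)$ of sections of $L$
such that $\tau^*\sigma_m=\zeta^m\sigma_m$, and such that $\sigma(p_i)$ lies on
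the line $q_i\subset\C^3$ for all $i$. Each eigenspace of $\tau$ is the space
of sections of a bundle of degree $d>j$ on $E/\tau$. So these triples form a
vector bundle $H$ of rank $3d-2j$ on $U$. The spaces
$$H^0\bigl(E/\tau,L_0^3(-p_1-\dots-p_j)\bigr)$$
form a vector bundle $G$ of rank $3d-j$.

Substituting $\sigma$ in the equation of $E'$ gives a section of
$G\otimes\mathcal O(3)$ on $\mathbb P(H)$. Let $z$ be the direct image on $U$
of a cycle representing its localized top Chern class (\cite{Fu}, 14.1). Its
codimension is $(3d-j)-(3d-2j-1)=j+1$. Vector bundles on the $s$-line are
trivial, and $L$ and $\mathcal O_{E'}(1)$ are trivial away from the
$3$-torsion. Hence the Chern classes of $H$ and $G$ vanish, and $z$ is
rationally equivalent to zero on $U$. For the closure $\bar z$, it follows that
$\Pi\bar z=0$ in $\Hom(M_c,M)$.

A zero of the section defines a morphism $\phi:E\to E'$ that commutes with
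$\tau$. It is not constant, since $\tau$ has no fixed point on $E'$. Its degree
is at most $d$, with equality only if $\sigma$ has no base point. So $\bar z$
is supported over $C_1\cup\dots\cup C_d$, and $\Pi\bar z$ is an element of
$\cC$. It acts as zero on $S$ by Lemma~\ref{cusp}.

Over a generic point of $C_d$ we have $\Hom(E,E')=\Z\phi_0$, with
$\deg\phi_0=d$. Then $\phi=\pm\phi_0+y$ and $\sigma$ has no base point. The
condition $\phi^*\mathcal O(1)\cong L$ leaves finitely many $y$. The zero locus
there is a finite union of graphs $q_i=\phi(p_i)$. These have the expected
dimension, so their multiplicities are positive. Since $j$ is even, each
induces the same map on $V_j$ as $\phi_0$.

It remains to see that at least one graph occurs. As $\phi_0$ is cyclic, the
level structures can be chosen so that $\phi_0(\tau)=\tau$. The linearized
bundle $\mathcal O_{E'}(1)$ descends to a bundle of degree~$1$ on $E'/\tau$. As
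$y$ varies, its pull-back by $\phi_0+y$ runs through all of
$\mathrm{Pic}^d(E/\tau)$, and so it equals $L_0$ for some $y$.
\end{proof}

Lemmas~\ref{nil} and~\ref{relation} together give the statement we need.

\begin{tm}\label{algebraic}
The algebra $\cH$ has a nilpotent ideal of finite codimension. In particular,
every square matrix over $\cH$ is a root of a nonzero rational polynomial.
\end{tm}

\section{The contribution of the endoscopic forms}

In this section we reach all endoscopic classes by correspondences from
genus~$1$. For $k=3$ this is known, by work of Sweeting \cite{Sw} that extends
a result of Lemma \cite{Le}. They use period integrals; we use an intersection
calculation that works for all $k$. Put
$$a=j+k-3,\quad b=k-3,\quad w=a+b+4,\quad P=P_{2,(a,b)},\quad I=R\Gamma(P).$$
Write $\IH^i$ for $\IH^i(A_2^*,V_{a,b})$, and $s_m$ for the dimension of the
space of cusp forms of weight $m$ for $\SL(2,\Z)$. Let $\rho_f$ be the Galois
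representation of an eigenform $f$, and $F_p$ a geometric Frobenius element.

For $(a,b)\ne(0,0)$ we use the following facts (\cite{Pe2}, Thm.~2.1 and its
proof in \S4).
\begin{itemize}
\item[(P1)] The group $\IH^i$ vanishes for $i\ne3$, unless $a=b$ is even. In
that case the only further groups are $\IH^2$ and $\IH^4$, each of dimension
$s_w$.
\item[(P2)] The group $\IH^3$ equals $H^3_!$, and the Hecke operators $T(p)$
act semisimply on it. Each system $\pi$ of eigenvalues has the form
$\tr\rho_\pi(F_p)$, with $\rho_\pi$ semisimple of dimension~$4$. The Galois
constituents of the eigenspace are constituents of $\rho_\pi$.
\item[(P3)] The systems that do not belong to holomorphic cusp forms correspond
to the pairs $(f_1,f_2)$ of normalized cuspidal eigenforms of weights $w$ and
$j+2$. For such an {\em endoscopic} system,
$\rho_\pi=\rho_{f_1}\oplus\rho_{f_2}(-b-1)$, and the eigenspace is
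$\rho_{f_2}(-b-1)$.
\end{itemize}

A correspondence from $(B_1,M_1)$ to $(B_2,M_2)$ consists of a proper map
$(c_1,c_2):C\to B_1\times B_2$ and a morphism $c_1^*M_1\to c_2^!M_2$.
Correspondences compose over fiber products. If the $B_i$ are proper, they act
on $R\Gamma$.

Pull-back along the isogenies that multiply the polarization by $p$ is a
correspondence on $(\cA_2,\cV_{a,b})$. By Lemma~\ref{open} and (E), it extends
to a correspondence $T(p)$ on $(A_2^*,P)$, supported on the Satake
compactification of the space of these isogenies. The support and cosupport
conditions leave only one extension for the realization. So $T(p)$ induces the
usual Hecke operator.

For the rest of this section let $j>0$. Put $\cZ=\cA_1\times\cA_1$, and let $q$
be its first projection. The map $\mu:\cZ\to\cA_2$ is finite and unramified.
Its normal bundle is dual to the product of the two Hodge bundles, and hence is
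torsion. The restriction of $V_{a,b}$ to $\SL(2)\times\SL(2)$ contains
$V_j\boxtimes V_0$ exactly once. The inclusion and the projection are built
from permutations, projections to the two factors, and polarizations. They
therefore define morphisms
$$q^*\cV_j\otimes\LL^b\xrightarrow{\ \iota\ }\mu^*\cV_{a,b}
\xrightarrow{\ \iota'\ }q^*\cV_j\otimes\LL^b,$$
with $\iota'\iota=1$ on the realizations. By purity these are correspondences,
and by (E) they extend to $A_1^*\times A_1^*$. With
$S'=S[j+2]\otimes\LL^{b+1}$, we obtain morphisms of Chow motives
$$u:S'\to I,\qquad v:I\to S'.$$

\begin{lm}\label{gram}
For every polynomial $T$ in the $T(p)$, the endomorphism $vTu$ lies in $\cH$.
\end{lm}

\begin{proof}
We may assume $T=T(p_1)\cdots T(p_r)$. Put $\nu=p_1\cdots p_r$. Let $X$ be the
part over $Y\times Y$ of the fiber product that supports $vTu$. An interior
point of $X$ gives an isogeny
$$\Phi=\begin{pmatrix}\alpha&\beta\\ \gamma&\delta\end{pmatrix}:
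E_1'\times E_2'\to E_1\times E_2$$
with multiplier $\nu$, and its image in $Y\times Y$ is $(E_1,E_1')$. The number
$m=\deg\alpha=\deg\delta$ is locally constant, and
$\deg\beta=\deg\gamma=\nu-m$. At a boundary point of $X$, both $E_2$ and $E_2'$
are the cusp, and $E_1$ and $E_1'$ are related by an isogeny of degree $\nu$.

Let $X_0$ be the locus $m=0$. There $\beta$ and $\gamma$ are isogenies of
degree $\nu$. So $X_0$ is finite over $Y\times Y$, and hence it is open and
closed in $X$. As a stack it is \'etale over both copies of $\cZ$. By the
excess intersection formula \cite{Fu,DJK}, its contribution is divisible by the
first Chern class of the normal bundle of $\mu$, and is therefore zero. The
rest of $X$ lies over $C_1\cup\dots\cup C_\nu$. Thus the class of $vTu$ in
$\Hom(M_c,M)$ comes from $\cC$, and Lemma~\ref{cusp} applies.
\end{proof}

\begin{lm}\label{spherical}
There is a rational polynomial $R$ of degree exactly $b$ such that
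$$\iota'\,x\,\iota=R(\det x_{11})\,\Sym^j(x_{11})$$
for every $x\in\Sp(4)$, where $x_{11}$ is the block of $x$ that belongs to the
first symplectic plane.
\end{lm}

\begin{proof}
The left side is invariant under $1\times\SL(2)$ on both sides. The quotient
$\Sp(4)/(1\times\SL(2))$ is the quadric $\det x_{11}+\det x_{21}=1$. The
functions on it that are invariant under $1\times\SL(2)$ are the polynomials in
$x_{11}$. Equivariance under $\SL(2)\times1$ on both sides then forces the
stated form, with $R(1)=1$.

Restrict to the rotations of the two planes into each other. There
$x_{11}=\cos\theta$, and the left side is a trigonometric polynomial of degree
at most $a+b=j+2b$. So $\deg R\le b$. Now fix $j$ and let $b$ vary. The
polynomials $R$ are linearly independent, because they give matrix coefficients
of inequivalent irreducible representations. Hence $\deg R=b$.
\end{proof}

Let $T_m$ be the classical Hecke operators, and $\sigma_1(m)$ the sum of the
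divisors of $m$.

\begin{lm}\label{formula}
There are rational numbers $\epsilon(p)$ such that, on the cohomology of $S'$,
$$vT(p)u=\sum_{m=1}^{p-1}\sigma_1(p-m)\,p^bR(m/p)\,T_m+\epsilon(p)\,T_p.$$
For each prime $\ell>5$, the $\epsilon(p)$ with $p\ne\ell$ are bounded in
$\Q_\ell$.
\end{lm}

\begin{proof}
We keep the notation of Lemma~\ref{gram}, with $\nu=p$. Let $0<m<p$. Then
$\alpha$ and $\gamma$ have coprime degrees, so $(\alpha,\gamma)$ embeds $E_1'$
in $E_1\times E_2$ as a curve of degree $p$. The complementary elliptic curve
also has degree $p$, and $(\beta,\delta)$ must map $E_2'$ isomorphically onto
it.

Thus the locus $X_m$ is the stack of triples $(E_1',\alpha,\gamma)$. It is a
smooth curve, so the intersection is transversal. It is finite \'etale of
degree $\sigma_1(p-m)$ over the stack of pairs $(E_1',\alpha)$. By
Lemma~\ref{spherical}, applied to $p^{-1/2}\Phi^*$, we have
$$\iota'\Phi^*\iota=p^bR(m/p)\Sym^j\alpha^*.$$
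This gives the terms with $m<p$.

The remaining part of $X$, where $m=p$ or the point lies on the boundary, is
open and closed and lies over $C_p$. Its contribution is a class in
$H^2_{C_p}(Y\times Y,V_j\boxtimes V_j)$. Such a class is determined by the map
of local systems that it induces on a dense open subset of $C_p$. This map is
$\epsilon(p)\Sym^j\alpha^*$ for some $\epsilon(p)\in\Q$.

To bound $\epsilon(p)$, choose $\Z_{(\ell)}$-lattices in $V_j$ and $V_{a,b}$
that are stable under isogenies of degree prime to $\ell$. Deligne's formula
for the intermediate extension, by iterated truncated direct images, gives
models of the two intersection complexes over $\Z_{(\ell)}$. This formula is
functorial and commutes with finite direct images that respect the strata. So
all $T(p)$ with $p\ne\ell$ are correspondences on the integral model. The
realizations of $u$ and $v$ become integral after multiplication by a power of
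$\ell$. Hence there is an $r$, independent of $p$, such that
$\ell^r\epsilon(p)\Sym^j\alpha^*$ preserves the lattices. But $\Sym^j\alpha^*$
is an isomorphism of lattices.
\end{proof}

Fix an endoscopic pair $(f_1,f_2)$, and put $\sigma_1(0)=-1/24$.

\begin{lm}\label{rankin}
As a function of the prime $p$, the sum
$$\sum_{m=1}^{p}\sigma_1(p-m)\,p^bR(m/p)\,a_m(f_2)$$
is a $\overline\Q$-linear combination of powers of $p$ and of functions
$p^ia_p(f)$, with $f$ a cuspidal eigenform of weight $w-2i$. In this
combination the coefficient of $a_p(f_1)$ is nonzero.
\end{lm}

\begin{proof}
Write $R(x)=\sum_ir_ix^i$, $G_2=\sum_{m\ge0}\sigma_1(m)q^m$ and $D=q\,d/dq$.
The sum is the $p$th coefficient of
$$\varphi=\sum_ir_i\,D^{b-i}(G_2\cdot D^if_2),$$
a quasimodular form of weight $w$. By \cite{KZ}, $\varphi$ is the sum of a
multiple of $D^{w/2-1}G_2$ and of terms $D^i\varphi_i$, with $\varphi_i$
modular of weight $w-2i$. This gives the first assertion.

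Modulo derivatives of quasimodular forms, $\varphi$ is congruent to
$(-1)^br_b\,f_2\,D^bG_2$, and $r_b\ne0$. Pass to the nearly holomorphic
completions. Then $D$ becomes the Maass operator $\partial$, whose image is
orthogonal to $f_1$. So $\langle\varphi_0,f_1\rangle$ is a nonzero multiple of
$\langle f_2\,\partial^bG_2^*,f_1\rangle$. By \cite{Shi}, Thm.~2, this is a
nonzero multiple of the value at $s=w-1-b$ of $\sum_ma_m(f_1)a_m(f_2)m^{-s}$.
In the unitary normalization this value is $L(1,f_1\times f_2)/\zeta(2)$, which
is nonzero by \cite{Sha}.
\end{proof}

Choose a prime $\ell>5$ that splits completely in the coefficient fields of
$f_1$ and $f_2$. Write $\rho_1$ and $\rho_2$ for their $\ell$-adic
representations, and put $N=\ker\rho_2$.

\begin{lm}\label{goursat}
The restriction of $\rho_1$ to $N$ is absolutely irreducible.
\end{lm}

\begin{proof}
Both representations have open image in $\mathrm{GL}(2,\Q_\ell)$ \cite{Ri}. The
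Lie algebra of $\rho_1(N)$ is an ideal of $\mathfrak{gl}_2$, and it suffices to
show that it contains $\mathfrak{sl}_2$. If it does not, Goursat's lemma shows
that the derived Lie algebra of the image of $\rho_1\oplus\rho_2$ is the graph
of an isomorphism $\mathrm{ad}^0\rho_1\cong\mathrm{ad}^0\rho_2$. This is
impossible, since the largest Hodge--Tate weights are $w-1$ and $j+1$.
\end{proof}

Let $e_\pi$ be the projector of $\IH^3\otimes\overline\Q_\ell$ onto the
eigenspace of $\pi$. The cohomology of $S'$ is a sum of distinct irreducible
Galois modules. So $ve_\pi u$ acts on the summand $\rho_2(-b-1)$ by a scalar
$c_\pi$, and $vT(p)u$ acts there by $\sum_\pi c_\pi\tr\rho_\pi(F_p)$. If
$c_\pi\ne0$, then $\rho_2(-b-1)$ is a constituent of $\rho_\pi$, by (P2).

Suppose that $c_\pi=0$ for $\pi=(f_1,f_2)$. Then $\rho_1$ is not a constituent
of any $\rho_\pi$ with $c_\pi\ne0$. Lemmas~\ref{formula} and~\ref{rankin} now
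give a finite linear combination
$$\chi=\sum_\varrho y_\varrho\tr\varrho,\qquad y_{\rho_1}\ne0,$$
of characters of distinct irreducible representations of dimension $\le2$, such
that
$$\chi(F_p)=\bigl(\epsilon(p)+p^b/24\bigr)\tr\rho_2(F_p)\qquad(p\ne\ell).$$
The factor in parentheses is bounded. By Chebotarev's theorem, $|\chi|_\ell$ is
at most a constant times $|\tr\rho_2|_\ell$ on the whole Galois group. A
complex conjugation $F_\infty$ has trace zero in $\rho_2$. Hence $\chi$
vanishes on the coset $F_\infty N$.

No $\varrho\ne\rho_1$ in the sum becomes isomorphic to $\rho_1$ on $N$. For by
Lemma~\ref{goursat}, such a $\varrho$ would be the twist of $\rho_1$ by a
character. Both $\varrho$ and $\rho_1$ are unramified outside $\ell$,
crystalline at $\ell$, and pure of weight $w-1$. So that character would be
trivial.

The restrictions of the $\varrho$ to the normal subgroup $N$ are semisimple.
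Matrix coefficients of inequivalent irreducible representations of $N$ are
linearly independent. It follows that $y_{\rho_1}\rho_1(F_\infty)=0$, a
contradiction. This establishes the following.

\begin{tm}\label{endoscopic}
For every endoscopic system $\pi=(f_1,f_2)$, the map $ve_\pi u$ is nonzero on
$\rho_{f_2}(-b-1)$. Consequently $e_\pi uve_\pi$ is invertible on the
eigenspace of $\pi$.
\end{tm}

\section{The contribution of the Humbert surfaces}

We turn to the even cohomology in (P1). Let $a=b$ be even, with $a\ge10$. We
show by a dimension count that $\IH^2$ is algebraic. General results of this
type are proved in \cite{BMM} by means of the theta correspondence.

For $\Delta>0$, let $\cZ_\Delta$ be the stack of principally polarized abelian
surfaces with a symmetric endomorphism of discriminant $\Delta$, taken modulo
$\Z$. It is a smooth surface, finite and unramified over $\cA_2$. Let $x$ be
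twice the traceless part of the endomorphism, so that $x^2=\Delta$. It defines
a morphism $\LL\to\cV_{1,1}$ over $\cZ_\Delta$. Project its $a$th power to
$\cV_{a,a}$ and apply the Gysin map. This gives a class
$z_\Delta\in H^2(\cA_2,V_{a,a})$. By (E), this class is induced by a morphism
$\LL^{a+1}\to I$.

\begin{lm}\label{humbert}
The classes $z_\Delta$ span a space of dimension at least $s_{a+2}+s_a+1$.
\end{lm}

\begin{proof}
We restrict to $\cZ$. Modulo $\Z$, a symmetric endomorphism of $E_1\times E_2$
is given by an integer $r$ and a homomorphism $\phi:E_1\to E_2$, and
$\Delta=r^2+4\deg\phi$. The components of the fiber product with $\phi\ne0$ are
smooth curves. Those with $\phi=0$ contribute nothing, since the normal bundle
of $\mu$ is torsion.

Up to twists, $V_{1,1}$ restricts to $\Q\oplus(V_1\boxtimes V_1)$. Write
$x=(r,y)$ accordingly, so that $y^2=4\deg\phi$. The dual of $V_{a,a}$ is the
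space of harmonic polynomials of degree $a$ in $x$. It contains the polynomials
$$h_a(y)\qquad\text{and}\qquad(y^2-2ar^2)\,h_{a-2}(y),$$
where $h_m$ is harmonic of degree $m$. They define projections of $V_{a,a}$ to
$V_a\boxtimes V_a$ and to $V_{a-2}\boxtimes V_{a-2}$.

Identify $H^2(\cZ,V_m\boxtimes V_m)$ with
$\Hom\bigl(H^1_c(Y,V_m),H^1(Y,V_m)\bigr)$. Up to nonzero constants that do not
depend on $\Delta$, the two projections of $z_\Delta$ are
$$\sum_{r^2+4m=\Delta,\ m>0}\bigl(T_m,\ (4m-2ar^2)\,T_m\bigr).$$
Modulo terms with smaller index, $z_{4m}$ gives $(T_m,4mT_m)$ and $z_{4m+1}$
gives $2(T_m,(4m-2a)T_m)$. By induction, the span contains all $(T_m,0)$ and
all $(0,T_m)$. Its dimension is therefore $s_{a+2}+s_a$.

The class $z_1$ projects to zero, so it remains to show that $z_1\ne0$. The
stack $\cZ_4$ has two components: a copy of $\cZ_1$ and the bielliptic locus.
Pull-back along an isogeny with multiplier $2$ multiplies discriminants by $4$,
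and every bielliptic Jacobian has such an isogeny to a product. Hence
$T(2)z_1=c\,z_4+c'z_1$ with $c\ne0$. The projection $(T_1,4T_1)$ of $z_4$ is
nonzero, because $a\ge10$. So $z_1\ne0$.
\end{proof}

The dimension formula for cusp forms gives $s_{a+2}+s_a+1=s_{2a+4}$, which is
the dimension of $\IH^2$. An ample class on $A_2^*$ defines a morphism
$I\otimes\LL\to I$. By the hard Lefschetz theorem it maps $\IH^2$ onto $\IH^4$.
We arrive at the following.

\begin{tm}\label{tate}
Let $a=b\ge10$ be even, and put $J=(\LL^{a+1}\oplus\LL^{a+2})^{\oplus s_w}$.
There is a morphism $J\to I$ whose realization is an isomorphism onto
$\IH^2\oplus\IH^4$.
\end{tm}

\section{The construction of the Siegel motive}

We can now prove Theorem~B. By Theorem~\ref{relative}, $I$ is a summand of the
motive of $\mbar{2,n}$. We have to find a summand of $I$ with realization
$H^3_{\rm hol}$.

First let $j=0$. There are no endoscopic systems, since $s_2=0$. If $k$ is
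even, then $I$ itself has the required realization, by (P1)--(P3). If $k$ is
odd and $k<35$, there are no cusp forms \cite{Ig}, and we take the zero motive.
For the other odd $k$, use the morphism $J\to I$ of Theorem~\ref{tate}. By
Lemma~\ref{open}, its dual is a morphism $I\to J$ that is bijective on the even
cohomology. The composition $J\to J$ is an isomorphism, since $J$ is a sum of
Tate motives. The complement of $J$ in $I$ has realization
$\IH^3=H^3_{\rm hol}$.

Now let $j>0$, so that the realization of $I$ is $\IH^3$. The $T(p)$ generate a
semisimple commutative algebra of endomorphisms of $\IH^3$. The endoscopic
systems form a set that is stable under conjugation over $\Q$. They therefore
define a direct factor of this algebra. Choose a basis $t_1,\dots,t_r$ of this
factor, and let $t_1',\dots,t_r'$ be the dual basis for the trace form. Then
$$\sum_it_i\otimes t_i'=\sum_{\pi\ \text{endoscopic}}e_\pi\otimes e_\pi.$$
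Lift the $t_i$ and the $t_i'$ to polynomials in the endomorphisms $T(p)$ of
$I$, and put
$$U=(t_iu)_i:S'^{\oplus r}\to I,\qquad V=(vt_i')_i:I\to S'^{\oplus r},
\qquad\Theta=UV.$$
The realization of $\Theta$ is the sum of the $e_\pi uve_\pi$ over the
endoscopic systems. It is zero on $H^3_{\rm hol}$. By
Theorem~\ref{endoscopic}, it is invertible on the endoscopic part.

By Lemma~\ref{gram}, $VU$ is a matrix over $\cH$. By Theorem~\ref{algebraic},
there is a nonzero rational polynomial $F$ with $F(VU)=0$. Then
$$\Theta F(\Theta)=U\,F(VU)\,V=0$$
modulo rational equivalence. So $\Q[\Theta]\subset\End(I)$ is
finite-dimensional. It contains an idempotent $\Pi_{j,k}$ such that $\Theta$ is
nilpotent on its image and invertible on its kernel. The realization of the
image is $H^3_{\rm hol}$, which proves Theorem~B.

The kernel is isomorphic, through $V$, to a summand of a sum of copies of
$S[j+2]\otimes\LL^{k-2}$. So what has been removed from $I$ is of genus~$1$
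origin as a Chow motive. Finally, in all weights the operators
$\Pi_{j,k}T(p)\Pi_{j,k}$ act on the motive of Theorem~B. Modulo homological
equivalence, and after extension of the coefficients, they split it according
to the Hecke eigenvalues of the Siegel cusp forms.

\end{document}
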